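\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\fa{\mathfrak a}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\bG{\mathbf G}
\newcommand\bX{\mathbf X}
\newcommand\bY{\mathbf Y}
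\newcommand\eps{\varepsilon}
\newcommand\prin{{\mathrm{pr}}}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\abs[1]{\lvert#1\rvert}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ann{ann}
\DeclareMathOperator\Lie{Lie}

\begin{document}

\title{Singular stacky reduction and Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poincar\'e duality, the Hodge decomposition, the hard Lefschetz theorem and the Hodge-Riemann relations for the $L^2$-cohomology of singular symplectic quotients of compact K\"ahler manifolds by groups of isometries that need not be closed. The results extend to K\"ahler stacks with a proper action of an \'etale Lie group stack.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A symplectic quotient by a group that is not closed is usually neither a manifold nor an algebraic variety. Hoffman and Sjamaar~\cite{HS} showed that at a regular value of the moment map it is an \'etale symplectic stack, the basic examples being Prato's toric quasifolds~\cite{Pr}. This paper is about singular values, where irrationality becomes essential. A regular value stays regular when the group is perturbed to a closed one, just as a simple polytope can be perturbed to a rational one. At a singular value every such perturbation may change the singularities, just as Perles' polytope~\cite[\S\,5.5]{Gr} has no rational realization. A singular quotient can be given a derived structure, as anticipated in~\cite{HS}; see Sheshko~\cite{Sh}. We ask instead whether it has a good cohomology theory.

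The answer is known to be yes in two cases, for unrelated reasons. The quotient of a polarized projective manifold by a compact group is a projective variety. Its intersection cohomology, which was studied by Kirwan~\cite{Ki}, satisfies the hard Lefschetz theorem and the Hodge-Riemann relations by work of Beilinson, Bernstein, Deligne and Gabber~\cite{BBD} and Saito~\cite{Sa}. The quotient of a projective space by a subgroup of the torus is described by a convex polytope and is stratified by quasifolds; see Battaglia~\cite{Ba} and the survey~\cite{BP}. Here there is a combinatorial substitute for intersection cohomology~\cite{BBFK}, \cite{BrLu}, for which the same theorems were proved by Karu~\cite{Ka}. (See~\cite{AHL} for a recent algebraic framework.) Neither theory covers, for example, the quotient of a flag manifold by an irrational subgroup of the maximal torus. For such quotients we know of a Hodge theory only at regular values, where El Kacimi-Alaoui's results~\cite{EK} on foliations apply, as in Battaglia and Zaffran~\cite{BZ}.

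Our principal result, Theorem~\ref{theorem;kaehler}, treats all these quotients at once. Let a compact Lie group act on a compact K\"ahler manifold by Hamiltonian isometries and let $N$ be any connected Lie subgroup. The regular part of the symplectic quotient by $N$ is a K\"ahler stack $\bY$, which in general is neither separated nor complete. The theorem says that the $L^2$-cohomology of $\bY$ has a Hodge decomposition and satisfies the hard Lefschetz theorem and the Hodge-Riemann relations. There is no condition on the singularities, and $N$ need not be closed or abelian. If $N$ is closed, the $L^2$-cohomology is the intersection cohomology of the quotient. The theorem then gives, for the reduced metric, the Hodge theory that Cheeger, Goresky and MacPherson~\cite{CGM} proposed for singular varieties. Earlier results of that kind, for isolated singularities, are due to Cheeger~\cite{Ch83}, Br\"uning and Lesch~\cite{BL93}, and Pardon and Stern~\cite{PS}.

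The proof rests on a second result, Theorem~\ref{theorem;stokes}, which requires no complex structure. It states that Stokes' formula holds for square-integrable forms on $\bY$, and that the $L^2$-cohomology is finite-dimensional and satisfies Poincar\'e duality. We obtain it by adapting Cheeger's analysis of cones~\cite{Ch80} to the local normal form that underlies the work of Sjamaar and Lerman~\cite{SL}. We then exhibit $\bY$ as a limit of \emph{complete} K\"ahler quotients. Stokes' formula forces the resolvents of their Laplacians to converge to the resolvent on $\bY$, and so the K\"ahler identities survive in the limit. Approximation by complete metrics is a technique of Demailly~\cite{De}, which Ohsawa~\cite{Oh} applied to singular spaces. We use neither a resolution of singularities nor a decomposition theorem.

A third result, Theorem~\ref{theorem;proper}, extends the theory to the Hamiltonian stacks of~\cite{HS}. It says that a compact Hamiltonian stack with a proper action of a compact Lie group stack (with finitely generated fundamental group) is the quotient of a compact orbifold by a vector group, as in Prato's construction. This is a counterpart of a theorem of Haefliger and Salem~\cite{HaSa} on Riemannian foliations. It follows that the first two theorems hold for the reduction of such a stack by an arbitrary Lie subalgebra.

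Convex polytopes serve as a running example. In Section~\ref{section;polytope} we explain how Karu's unimodality theorem follows from Theorem~\ref{theorem;kaehler}. We do not give a formula for the Betti numbers of a general quotient, and we do not treat ambient stacks that admit no proper action.

\section{Notation and conventions}

Manifolds are smooth, Hausdorff, second countable and of pure dimension. For stacks, which are printed in boldface, we use the terminology of~\cite{HS}. A moment map is equivariant and satisfies $d\Phi^\xi=\iota_\xi\omega$. The stabilizer of a point $x$ in a group $K$ is $K_x$, and for a subspace $\fn$ of $\fk=\Lie(K)$ we put $\fn_x=\fn\cap\fk_x$. Differential forms have complex coefficients. We write $U\Subset U'$ if $U$ is relatively compact in $U'$.

A \emph{Hilbert complex} is a finite complex of Hilbert spaces whose differential $d$ is closed and densely defined. We need two standard facts~\cite{BL92}. First, the Laplacian $\Delta=dd^*+d^*d$ is self-adjoint, and $u=(1+\Delta)^{-1}a$ satisfies
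\begin{equation}\label{equation;resolvent}
\norm a^2=\norm u^2+2\norm{du}^2+2\norm{d^*u}^2+\norm{dd^*u}^2+\norm{d^*du}^2.
\end{equation}
Second, if the cohomology is finite-dimensional, then $d$ has closed range and the cohomology is isomorphic to $\ker\Delta$. In that case there is a bounded operator $P$ of degree $-1$ such that
\begin{equation}\label{equation;homotopy}
dP+Pd=1-\Pi
\end{equation}
on the domain of $d$, where $\Pi$ is the orthogonal projection onto $\ker\Delta$.

\section{Singular quotients and square-integrable forms}

In this section we describe the quotients to be studied, define their $L^2$-cohomology, and put the $L^2$-complex in a local normal form.

\subsection{Reduction data}

We allow disconnected groups for the sake of an induction, and presymplectic manifolds for the sake of stacks.

\begin{definition}\label{definition;datum}
A \emph{reduction datum} $(M,\omega,K,\Phi,\fn)$ consists of a compact Lie group $K$, a $K$-manifold $M$, an invariant closed real $2$-form $\omega$, a moment map $\Phi\colon M\to\fk^*$, and a $K$-invariant subspace $\fn$ of $\fk$, such that
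\begin{enumerate}
\item $K$ acts trivially on $\fk/\fn$;
\item there is a $K$-invariant subspace $\fh$ of $\fn$ which acts locally freely, whose orbits are the leaves of $\ker(\omega)$, and on which $\Phi$ vanishes.
\end{enumerate}
The datum is \emph{symplectic} if $\fh=0$. It is \emph{K\"ahler} if $\ker(\omega)$ is given a $K$-invariant transverse complex structure for which $\omega$ is a K\"ahler form on the local leaf spaces.
\end{definition}

The \emph{zero fibre} of the datum and its \emph{regular part} are
\[
Z=\Phi^{-1}(\ann(\fn)),\qquad Z^\circ=\{\,x\in Z\mid\fn_x=0\,\}.
\]
The map $\Phi|_\fn\colon M\to(\fn/\fh)^*$ is a submersion wherever $\fn_x=0$. So $Z^\circ$ is a manifold, and the null foliation of $\omega|_{Z^\circ}$ consists of the orbits of the connected Lie subgroup $N$ with Lie algebra $\fn$. We call the symplectic stack $\bY=[Z^\circ/N]$ the \emph{regular part of the quotient} and denote its dimension by $2n$. If the datum is K\"ahler, then so is $\bY$, since K\"ahler reduction is a local construction.

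We denote by $Z^\prin$ the set of points of $Z^\circ$ near which the $K$-orbit type of $Z^\circ$ is constant. It is open in $Z^\circ$ and its complement has measure zero. For $U\subseteq Z$ we put $U^\prin=U\cap Z^\prin$.

\begin{example}\label{example;subgroup}
Let a compact Lie group act in a Hamiltonian fashion on a symplectic manifold, let $N$ be any connected Lie subgroup, and let $K$ be the closure of $N$. Then $K$ preserves $\fn$, so $[\fn,\fk]\subseteq\fn$. Hence $N$, and therefore $K$, acts trivially on $\fk/\fn$, and we have a symplectic datum. Reduction at a nonzero level is included by taking the product with a coadjoint orbit.
\end{example}

\begin{example}\label{example;polytope}
Every convex polytope $Q$ can be written as $A\cap\R_{\ge0}^d$, where $A$ is an affine subspace of the hyperplane $\sum y_i=1$ that meets the open orthant. Let $M$ be the unit sphere of $\C^d$ with the action of the $d$-torus $K$, and let $\Phi(z)=(\abs{z_i}^2)_i-y^0$ for some $y^0\in A$. Let $\fn$ be the annihilator of $A-y^0$ and $\fh$ the diagonal line. This is a K\"ahler datum with $Z/K=Q$ and $n=\dim Q$. We denote the regular part of the quotient by $\bY_Q$. If $Q$ is not simple, then $Z^\circ\ne Z$.
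\end{example}

\begin{remark}\label{remark;strata}
The set $Z^\circ$ may be empty, but for a symplectic datum this costs no generality, by a device from~\cite{SL}. Let $S$ be the stabilizer of a point of $Z$. The group $K'=N_K(S)/S$ acts on the components of $M^S$ of a given dimension that meet $Z$. Subtracting from $\Phi$ a locally constant function with values in $\ann(\fn)$ gives a moment map for $K'$. Together with the image of $\fn^S$ in $\fk'$ this is a new datum, which is K\"ahler if the old one is. The stratum of $Z$ of orbit type $S$ is made up of the manifolds $K\times_{N_K(S)}W$, where $W$ is the free locus of the new zero fibre $Z'$. Since $\fk=\fn+\fk^K$, such a manifold has the same invariant horizontal forms as $W$, and $W$ is a union of components of $(Z')^\prin$. Our theorems therefore apply to every orbit type stratum, in particular to the open ones.
\end{remark}

\subsection{The \texorpdfstring{$L^2$}{L2}-complex}\label{subsection;complex}

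Fix a $K$-invariant inner product on $\fn$. A \emph{$(K,\fn)$-manifold} is a $K$-manifold $W$ on which $\fn$ acts locally freely, together with an invariant metric on $TW/\fn$. The rank of this bundle is the \emph{transverse dimension} of $W$. The two metrics determine an invariant density $\nu$ on $W$. A form is \emph{horizontal} if it is annihilated by $\iota_\xi$ for all $\xi\in\fn$.

Let $\Omega_c(W)$ be the complex of smooth, compactly supported, $K$-invariant horizontal forms. Let $\cD(W)$ be the complex of all measurable $K$-invariant horizontal forms $\alpha$ such that $\alpha$ and its distributional derivative $d\alpha$ are square-integrable with respect to $\nu$. It is the domain of a Hilbert complex. Limits in $\cD(W)$ refer to the norm $\norm\alpha+\norm{d\alpha}$, and the cohomology of $\cD(W)$ is denoted by $H(W)$.

Given a reduction datum, an invariant Riemannian metric on $M$ induces a quotient metric on $TZ^\circ/\fn$. In the K\"ahler case we choose it so as to induce the given metric on $TM/\fh$, and then the quotient metric is the reduced K\"ahler metric. The \emph{$L^2$-cohomology} of $\bY$ is
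\[H_{(2)}(\bY)=H(Z^\circ).\]
If $Z$ is compact, any two metrics on $M$ are comparable along $Z$, so $H_{(2)}(\bY)$ does not depend on the metric.

\begin{remark}\label{remark;average}
If $N$ is dense in $K$, the smooth invariant horizontal forms on $Z^\circ$ are precisely the forms on the stack $\bY$. Suppose that a circle acts isometrically on a $(K,\fn)$-manifold, commutes with $K$, and has a bounded generator. Then Cartan's formula gives a bounded homotopy between the identity and the average over the circle. Hence enlarging $K$ by a central torus, as we did in Example~\ref{example;polytope}, does not change the cohomology.
\end{remark}

The bundle $TZ^\circ/\fn$ is oriented by $\omega^n$, so we have a Hodge operator $*$ on horizontal forms and an operator $\delta=-{*}d{*}$ on invariant horizontal forms. Such forms are locally pulled back from the local leaf spaces, on which $\delta$ is the usual codifferential. Let $\theta$ be a $K$-equivariant $\fn$-valued connection form on $Z^\circ$, and let $\Theta$ be the product of its components in an orthonormal basis. Orient $Z^\circ$ by $\omega^n\wedge\Theta$. For a horizontal $2n$-form $\eta$ put
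\[\int_\bY\eta=\int_{Z^\circ}\eta\wedge\Theta.\]
The $L^2$ inner product is then $\langle\alpha,\beta\rangle=\int_\bY\alpha\wedge{*}\bar\beta$.

\begin{lemma}\label{lemma;adjoint}
Let $\alpha$ and $\beta$ be locally square-integrable invariant horizontal forms on $Z^\circ$. Then $\delta\alpha=\beta$ in the sense of distributions if and only if $\langle d\gamma,\alpha\rangle=\langle\gamma,\beta\rangle$ for all $\gamma\in\Omega_c(Z^\circ)$.
\end{lemma}

\begin{proof}
Since $\fn$ is unimodular, every term of $d\Theta$ contains a component of the curvature of $\theta$, which is a horizontal $2$-form. Hence $\eta\wedge d\Theta=0$ for every horizontal $(2n-1)$-form $\eta$. Applying Stokes' theorem on $Z^\circ$ to $\gamma\wedge{*}\bar\alpha\wedge\Theta$, we see that $\delta\alpha=\beta$ if and only if
\[\int d\gamma\wedge{*}\bar\alpha\wedge\Theta=\int\gamma\wedge{*}\bar\beta\wedge\Theta\]
for all smooth compactly supported horizontal $\gamma$. Neither side changes when $\gamma$ is averaged over $K$.
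\end{proof}

\subsection{The local model}\label{subsection;model}

For questions that do not involve a complex structure we may assume the datum to be symplectic. Indeed, let $\theta_\fh$ be an equivariant $\fh$-valued connection form on $M$. On an invariant neighbourhood of $M\times\{0\}$ in $M\times\fh^*$ the form $\omega-d\langle\lambda,\theta_\fh\rangle$ is symplectic, with moment map $\Phi^\xi+\langle\lambda,\theta_\fh(\xi)\rangle$, and the zero fibre is $Z\times\{0\}$.

So let the datum be symplectic and let $x\in Z$. Write the symplectic slice at $x$ as $V_0\oplus V$, where $V_0$ is the $K_x$-fixed part and $V$ is a unitary $K_x$-module. Since $\fk_x/\fn_x$ embeds in $\fk/\fn$, the module $V$, with its quadratic moment map $\Phi_V$ and the subspace $\fn_x$, is a symplectic datum for the group $K_x$. Its zero fibre $Z_V$ is a cone. Choose a complement $\fa$ to $\fk_x+\fn$ in $\fk$ consisting of $K$-fixed vectors, which is possible because $\fk=\fn+\fk^K$.

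\begin{lemma}\label{lemma;model}
The orbit $Kx$ has a basis of invariant neighbourhoods in $Z$ of the form $U=K\times_{K_x}(B\times C)$, where $B$ is an open cube in $\fa^*\times V_0$ and $C$ is the intersection of $Z_V$ with an open ball about the origin. There is an isomorphism of complexes
\[\cD(U^\prin)\cong\Lambda\fa^*\otimes\cD(B\times C^\prin),\]
where $\Lambda\fa^*$ has zero differential and $B\times C^\prin$ is regarded as a $(K_x,\fn_x)$-manifold. It preserves smoothness and supports, and the $L^2$-norms on the two sides are equivalent.
\end{lemma}

\begin{proof}
Let $\fm_1$ be a $K_x$-invariant complement to $\fn_x$ in $\fn$. Then $\fm=\fm_1\oplus\fa$ is an invariant complement to $\fk_x$ in $\fk$. The point $\Phi(x)\in\ann(\fn)$ is fixed by $K$. By the normal form of Marle and Guillemin-Sternberg (see~\cite[\S\,2]{SL}), a neighbourhood of $Kx$ in $M$ is isomorphic to a neighbourhood of the zero section in $K\times_{K_x}(\fm^*\times V_0\times V)$, with moment map
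\[[k,\lambda,v_0,v]\longmapsto\Ad_k^*\bigl(\Phi(x)+\lambda+\Phi_V(v)\bigr).\]
This vanishes on $\fn=\fn_x\oplus\fm_1$ if and only if $\lambda\in\fa^*$ and $v\in Z_V$. The stabilizer of such a point $[1,\lambda,v_0,v]$ is $(K_x)_v$. This gives the neighbourhoods $U$ and shows that $U^\prin=K\times_{K_x}(B\times C^\prin)$.

Along $\{1\}\times B\times C^\prin$ we have $TU^\prin=\fm_1\oplus\fa\oplus TB\oplus TC^\prin$, and hence
\begin{equation}\label{equation;normal}
TU^\prin/\fn=\fa\oplus TB\oplus(TC^\prin/\fn_x).
\end{equation}
A $K$-invariant horizontal form on $U^\prin$ is the same as a $K_x$-invariant section over $B\times C^\prin$ of the exterior algebra on the dual of this bundle. So pullback along the map
\[\fa\times B\times C^\prin\longrightarrow U^\prin,\qquad(\xi,b,v)\longmapsto[\exp\xi,b,v],\]
identifies these forms with the $\fn_x$-horizontal forms that are invariant under $K_x$ and under translation by $\fa$. This is the required isomorphism.

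On a relatively compact part of the slice the metric of $M$ is comparable to a constant product metric on $\fm_1\oplus\fa\oplus\fm^*\oplus V_0\oplus V$. Comparable metrics induce comparable metrics on subquotients, with the same constants. So the metrics on the two sides of~\eqref{equation;normal} are uniformly comparable. It follows that along the slice the density of $U^\prin$ is comparable to the product of a constant density on $\fm$ and the density of $B\times C^\prin$. Integration over $K/K_x$ contributes a constant factor.
\end{proof}

\section{The \texorpdfstring{$L^2$}{L2} Stokes theorem}

The purpose of this section is to show that the singularities of the quotient contribute no boundary terms to Stokes' formula.

\begin{theorem}\label{theorem;stokes}
Let $(M,\omega,K,\Phi,\fn)$ be a reduction datum with compact zero fibre.
\begin{enumerate}
\item\label{item;dense} We have $\cD(Z^\circ)=\cD(Z^\prin)$, and $\Omega_c(Z^\prin)$ is dense in this space. The adjoint of $d$ is the operator $\delta$, defined on all square-integrable forms $\alpha$ for which $\delta\alpha$ is square-integrable.
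\item\label{item;finite} $H_{(2)}(\bY)$ is finite-dimensional and is isomorphic to the space $\cH$ of square-integrable invariant horizontal forms satisfying $d\alpha=\delta\alpha=0$.
\item\label{item;duality} The integral $\int_\bY\alpha\wedge\beta$ defines a perfect pairing between $H^k_{(2)}(\bY)$ and $H^{2n-k}_{(2)}(\bY)$.
\end{enumerate}
\end{theorem}

The proof is an induction, whose two steps we isolate first.

\subsection{Cylinders and cones}

\begin{lemma}\label{lemma;cylinder}
Let $W$ be a $(K,\fn)$-manifold and $I$ a bounded open interval.
\begin{enumerate}
\item\label{item;poincare} Pullback induces an isomorphism $H(W)\cong H(I\times W)$.
\item\label{item;fourier} Let $F\subseteq W$ be closed and invariant and let $J\subseteq I$ be compact. If every element of $\cD(W)$ supported in $F$ lies in the closure of $\Omega_c(W)$, then every element of $\cD(I\times W)$ supported in $J\times F$ lies in the closure of $\Omega_c(I\times W)$.
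\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item;poincare}~Write $\alpha=a(t)+dt\wedge b(t)$ and choose $\rho\in C_c^\infty(I)$ of integral $1$. The operators
\[E\alpha=\int_I\rho(s)a(s)\,ds,\qquad(T\alpha)(t)=\int_I\rho(s)\int_s^tb(\tau)\,d\tau\,ds\]
are bounded on $L^2$. The first is a chain map which is left inverse to the pullback $p^*$, and $dT+Td=1-p^*E$ in the sense of distributions.

\eqref{item;fourier}~Embed $I$ in a circle and expand $\alpha$ in a Fourier series. Taking partial sums commutes with $d$, so the series converges in $\cD$. Its terms are products of an exponential and a form $a_k+dt\wedge b_k$, where $a_k$ and $b_k$ are elements of $\cD(W)$ supported in $F$. Approximate finitely many of these by elements of $\Omega_c(W)$, and multiply by a function in $C_c^\infty(I)$ that equals $1$ near $J$.
\end{proof}

The next lemma is a version of Cheeger's~\cite{Ch80}. Let $L$ be a $(K,\fn)$-manifold with transverse metric $g$. The \emph{cone} $cL$ is $(0,1)\times L$ with transverse metric $dr^2+r^2g$.

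\begin{lemma}\label{lemma;cone}
Suppose that $L$ has odd transverse dimension $2m-1$ and that $H(L)$ is finite-dimensional.
\begin{enumerate}
\item\label{item;truncate} Pullback gives $H^k(cL)\cong H^k(L)$ for $k<m$, and $H^k(cL)=0$ for $k\ge m$.
\item\label{item;vertex} The elements that vanish for small $r$ are dense in $\cD(cL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $k$-form $\alpha=a(r)+dr\wedge b(r)$ has norm
\[\norm\alpha^2=\int_0^1\bigl(\norm{a(r)}^2+r^2\norm{b(r)}^2\bigr)r^{2m-1-2k}\,dr.\]
Let $P$ and $\Pi$ be the operators~\eqref{equation;homotopy} for $\cD(L)$. Extend them to the cone by $P\alpha=Pa-dr\wedge Pb$ and $\Pi\alpha=\Pi a+dr\wedge\Pi b$. Then $\Pi$ is bounded, and so is $r^{-1}P$, because $P$ lowers the degree. For $\alpha\in\cD(cL)$ we have
\begin{equation}\label{equation;cone}
d\Pi\alpha=\Pi d\alpha,\qquad\alpha=\Pi\alpha+dP\alpha+Pd\alpha.
\end{equation}
Indeed, after convolution in the variable $r$ the functions $a$ and $b$ become smooth with values in $\cD(L)$, and then~\eqref{equation;cone} is immediate from~\eqref{equation;homotopy}. The general case follows by passing to the limit.

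\eqref{item;truncate}~By~\eqref{equation;cone} it is enough to compute the cohomology of the image of $\Pi$. Choose a homogeneous orthonormal basis of harmonic forms on $L$. A basis element $\eta$ of degree $k$ contributes the forms $f\eta+h\,dr\wedge\eta$. They make up the two-term complex $f\mapsto f'$ in $L^2((0,1),r^c\,dr)$, where $c=2m-1-2k$ is odd. Given $h$ in this space, put
\[f(r)=-\int_r^1h\quad\text{if $c\ge1$},\qquad f(r)=\int_0^rh\quad\text{if $c\le-1$}.\]
In both cases the Cauchy-Schwarz inequality gives
\begin{equation}\label{equation;growth}
r^c\abs{f(r)}^2\le\text{const}\cdot r(1+\abs{\log r}).
\end{equation}
So $f$ is square-integrable and the differential is surjective. Nonzero constants are square-integrable if and only if $c\ge1$, that is, $k<m$. This proves~\eqref{item;truncate}, and it shows that every $f$ in the domain satisfies~\eqref{equation;growth}.

\eqref{item;vertex}~Let $\cD_0$ be the closure of the elements that vanish for small $r$. It is a subcomplex. Let $\chi_j(r)$ be $0$ for $r\le e^{-2j}$, $1$ for $r\ge e^{-j}$, and linear in $\log r$ in between, where $\abs{d\chi_j}=1/(jr)$. If $\beta\in\cD(cL)$ and $\norm{d\chi_j\wedge\beta}$ is bounded, then $\chi_j\beta$ converges weakly to $\beta$ in $\cD(cL)$, so $\beta\in\cD_0$. This applies to $P\alpha$ and $Pd\alpha$, because $r^{-1}P$ is bounded. It applies to $\Pi\alpha$ by~\eqref{equation;growth}, because
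\[\int_{e^{-2j}}^{e^{-j}}\frac{1+\abs{\log r}}{j^2r}\,dr\le3.\]
Now~\eqref{equation;cone} shows that $\alpha\in\cD_0$.
\end{proof}

\subsection{From local to global}

Consider a symplectic datum, with $Z$ not necessarily compact. For an invariant open $U\subseteq Z$ let $\cL(U)$ be the complex of forms on $U^\prin$ that belong to $\cD(U_1^\prin)$ for all invariant open $U_1\Subset U$. Invariant smooth functions on $M$ act on $\cL$, so $\cL$ is a complex of fine sheaves on $Z/K$. In particular we have Mayer-Vietoris sequences.

We call $x\in Z$ \emph{good} if $Kx$ has a basis of invariant open neighbourhoods $U\Subset Z$ such that $H(U^\prin)$ is finite-dimensional, and such that every element of $\cD(U^\prin)$ that vanishes outside a compact subset of $U$ lies in the closure of $\Omega_c(U^\prin)$.

\begin{lemma}\label{lemma;patch}
Suppose that all points of $Z$ are good.
\begin{enumerate}
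\item\label{item;patch} Every element of $\cD(Z^\prin)$ that vanishes outside a compact subset of $Z$ lies in the closure of $\Omega_c(Z^\prin)$.
\item\label{item;rank} For invariant open sets $U\Subset U'$ the restriction $H^k(\cL(U'))\to H^k(\cL(U))$ has finite rank.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item;patch}~Use an invariant partition of unity.

\eqref{item;rank}~We follow a classical argument (cf.~\cite[\S\,II.17]{Br}), by induction on $k$. Fix $U'$. Call a compact invariant subset $F$ of $U'$ \emph{small} if in degree $k$ the restriction from $U'$ to some invariant open neighbourhood of $F$ has finite rank. The restriction to a neighbourhood $U_0\Subset U'$ as in the definition of a good point factors through $H^k(U_0^\prin)$, so every orbit has a small neighbourhood.

Let $F_1$ and $F_2$ be small, with neighbourhoods $U_1$ and $U_2$, and choose invariant open sets $O_i$ with $F_i\subseteq O_i\Subset U_i$. The classes in $H^k(\cL(U'))$ that vanish on both $U_1$ and $U_2$ form a subspace of finite codimension. On $U_1\cup U_2$ they come from $H^{k-1}(\cL(U_1\cap U_2))$, whose image in $H^{k-1}(\cL(O_1\cap O_2))$ is finite-dimensional by induction. So their restrictions to $O_1\cup O_2$ span a finite-dimensional space, and $F_1\cup F_2$ is small. Hence the closure of $U$ is small.
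\end{proof}

\begin{proposition}\label{proposition;good}
Every point $x$ of the zero fibre of a symplectic datum is good. In the notation of \S\,\ref{subsection;model}, suppose that $V\ne0$. Let $L$ be the intersection of $Z_V^\prin$ with the unit sphere and let $2m=\dim V-2\dim\fn_x$. Then the cohomology of the stalk of $\cL$ at $x$ is
\begin{equation}\label{equation;stalk}
\Lambda\fa^*\otimes H^{<m}(L).
\end{equation}
If $V=0$, it is $\Lambda\fa^*$ for $x\in Z^\circ$ and zero otherwise.
\end{proposition}

\begin{proof}
We argue for all data simultaneously, by induction on the dimension and then on the number of components of $K_x$. By Lemmas~\ref{lemma;model} and~\ref{lemma;cylinder} it is enough to verify the two conditions for the neighbourhoods $C$ of the origin in $Z_V$. If $V=0$, then $C^\prin$ is a point or is empty, and there is nothing to prove. We may also assume that $L$ is not empty.

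If $V\ne0$, then $0\notin Z_V^\prin$, and after rescaling $C^\prin=cL$. The transverse dimension of $L$ is $2m-1$. The stabilizer of a nonzero vector of $V$ is a proper closed subgroup of $K_x$, so by induction Lemma~\ref{lemma;patch} applies to every invariant open subset of $V\setminus\{0\}$. The identity map of $\cD(L)$ factors as
\[\cD(L)\longrightarrow\cL(Z_V\setminus\{0\})\longrightarrow\cL(Z_V\cap\{1<r<2\})\longrightarrow\cD(L),\]
where the maps are pullback, restriction, and the operator $E$ from the proof of Lemma~\ref{lemma;cylinder}. By Lemma~\ref{lemma;patch}\eqref{item;rank} the space $H(L)$ is finite-dimensional.

Lemma~\ref{lemma;cone}\eqref{item;truncate} now gives $H(C^\prin)=H^{<m}(L)$. This is finite-dimensional and does not change when $C$ is shrunk, which yields~\eqref{equation;stalk}. Let $\alpha\in\cD(C^\prin)$ vanish near $r=1$. By Lemma~\ref{lemma;cone}\eqref{item;vertex} and a fixed cutoff near $r=1$, it is a limit of forms that vanish outside compact subsets of $C\setminus\{0\}$. These lie in the closure of $\Omega_c(C^\prin)$ by Lemma~\ref{lemma;patch}\eqref{item;patch}.
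\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem;stokes}]
We may assume the datum to be symplectic. By Proposition~\ref{proposition;good} and Lemma~\ref{lemma;patch}\eqref{item;patch}, $\Omega_c(Z^\prin)$ is dense in $\cD(Z^\prin)$. The space $\cD(Z^\circ)$ is a closed subspace of $\cD(Z^\prin)$ containing $\Omega_c(Z^\prin)$, so the two are equal. The description of the adjoint follows from Lemma~\ref{lemma;adjoint}. This proves~\eqref{item;dense}. Taking $U=U'=Z$ in Lemma~\ref{lemma;patch}\eqref{item;rank} we see that the cohomology is finite-dimensional, which gives~\eqref{item;finite}. By~\eqref{item;dense} the pairing in~\eqref{item;duality} descends to cohomology. It is perfect because $*$ preserves $\cH$ and $\int_\bY\alpha\wedge{*}\bar\alpha=\norm\alpha^2$.
\end{proof}

\begin{remark}\label{remark;intersection}
If $\fn=\fk$, then $\fa=0$, and~\eqref{equation;stalk} is the local condition that characterizes the intersection complex of middle perversity~\cite{GM}. As in~\cite{CGM} it follows that $H_{(2)}(\bY)$ is the intersection cohomology of the closure of $Z^\circ/K$ in the stratified space $Z/K$. In general the factor $\Lambda\fa^*$ records the directions in which an $N$-orbit is smaller than the $K$-orbit.
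\end{remark}

\section{Hodge theory of K\"ahler quotients}

This section contains the principal result. By Theorem~\ref{theorem;stokes} the Laplacian of the Hilbert complex $\cD(Z^\circ)$ is $\Delta=d\delta+\delta d$, and its domain consists of \emph{all} invariant horizontal forms $u$ such that
\begin{equation}\label{equation;domain}
u,\ du,\ \delta u,\ d\delta u,\ \delta du\in L^2.
\end{equation}
No boundary condition is imposed at the singularities. By a \emph{K\"ahler operator} we mean either multiplication by the reduced K\"ahler form or the projection onto the forms of a given type $(p,q)$. These are bounded operators of order zero.

\begin{theorem}\label{theorem;kaehler}
Let $(M,\omega,K,\Phi,\fn)$ be a K\"ahler datum with $M$ compact, and let $2n$ be the dimension of the regular part $\bY$ of the quotient.
\begin{enumerate}
\item\label{item;commute} The K\"ahler operators commute with $(1+\Delta)^{-1}$.
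\item\label{item;hodge} We have $H^k_{(2)}(\bY)=\bigoplus_{p+q=k}H^{p,q}$, where $H^{p,q}=\overline{H^{q,p}}$ consists of the classes of harmonic forms of type $(p,q)$.
\item\label{item;lefschetz} For $k\le n$ multiplication by $\omega^{n-k}$ is an isomorphism $H^k_{(2)}(\bY)\to H^{2n-k}_{(2)}(\bY)$.
\item\label{item;riemann} Let $k=p+q\le n$ and let $a\in H^{p,q}$ be a nonzero class with $\omega^{n-k+1}a=0$. Then
\[i^{p-q}(-1)^{k(k-1)/2}\int_\bY a\wedge\bar a\wedge\omega^{n-k}>0.\]
\end{enumerate}
\end{theorem}

Two lemmas precede the proof. The first settles the complete case and the second provides enough complete quotients.

\subsection{Complete quotients}

We call a K\"ahler datum \emph{complete} if $Z=Z^\circ$ and there is a proper invariant smooth function $\psi\colon Z\to\R$ whose differential is bounded in the reduced metric.

\begin{lemma}\label{lemma;complete}
For a complete K\"ahler datum the adjoint of $d$ is $\delta$, and the K\"ahler operators commute with $R=(1+\Delta)^{-1}$.
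\end{lemma}

\begin{proof}
We use Gaffney's cutoff argument~\cite{Ga}. Choose $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$ and put $\chi_j=\chi(\psi/j)$. These functions are invariant and compactly supported, and $d\chi_j\to0$ uniformly. So the compactly supported elements are dense in $\cD(Z)$. By Proposition~\ref{proposition;good} and Lemma~\ref{lemma;patch}\eqref{item;patch}, so is $\Omega_c(Z)$, and Lemma~\ref{lemma;adjoint} gives $d^*=\delta$.

Let $A$ be a K\"ahler operator and $a\in\Omega_c(Z)$. On the local leaf spaces, which are K\"ahler manifolds, $A$ commutes with the differential operator $d\delta+\delta d$. Hence the square-integrable form $v=ARa-RAa$ is a distributional solution of $v+d\delta v+\delta dv=0$. It is smooth by elliptic regularity on the local leaf spaces. Integration by parts gives
\[\norm{\chi_jv}^2+\norm{(d+\delta)(\chi_jv)}^2=\bigl\lVert\abs{d\chi_j}\,v\bigr\rVert^2.\]
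The right-hand side tends to $0$, so $v=0$.
\end{proof}

\begin{lemma}\label{lemma;approximate}
Under the hypotheses of Theorem~\ref{theorem;kaehler} there exist an invariant open set $M'\subseteq M$ with $M'\cap Z=Z^\circ$ and an invariant $\fh$-basic real $1$-form $\beta$ on $M'$ with the following property. For all small $\eps>0$ the forms
\[\omega_\eps=\omega+\eps\,d\beta,\qquad\Phi_\eps^\xi=\Phi^\xi-\eps\,\iota_\xi\beta,\]
together with the given transverse complex structure, define a complete K\"ahler datum $(M',\omega_\eps,K,\Phi_\eps,\fn)$.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_s$ be a basis of $\fn/\fh$. On the local leaf spaces of $\ker(\omega)$ it induces holomorphic vector fields, and
\[\sigma=\xi_1^{1,0}\wedge\dots\wedge\xi_s^{1,0}\]
is a holomorphic section of $\Lambda^sT^{1,0}$. The compact group $K$ acts on $\Lambda^s(\fn/\fh)$ by $\pm1$, so $\abs\sigma^2$ is an invariant smooth function on $M$. Let $M'$ be the set where it is positive. Then $\fn$ acts locally freely on $M'$. At points of $Z$ we have $\omega(\xi_i,\xi_j)=0$, so the Hermitian Gram matrix of the $\xi_i^{1,0}$ is a multiple of the real Gram matrix of the $\xi_i$. Hence $M'\cap Z=Z^\circ$.

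Put $\phi=\log\abs\sigma^2-c$, with $c$ so large that $\phi\le-1$ on $M'$. For a holomorphic section $\sigma$ of a Hermitian bundle with curvature $F$ one has $i\partial\bar\partial\log\abs\sigma^2\ge-\langle iF\sigma,\sigma\rangle/\abs\sigma^2$. Since $M$ is compact, it follows that $i\partial\bar\partial\phi\ge-c'\omega$ for some $c'>0$. The function $\psi=-\log(-\phi)$ is invariant and proper on $M'$, and
\[
i\partial\bar\partial\psi=\frac{i\partial\bar\partial\phi}{\abs\phi}+i\partial\psi\wedge\bar\partial\psi\ge-c'\omega+i\partial\psi\wedge\bar\partial\psi.
\]
Let $\beta=\frac i2(\bar\partial-\partial)\psi$, so that $d\beta=i\partial\bar\partial\psi$. For $0<\eps\le1/(2c')$ we get
\[\omega_\eps\ge\tfrac12\omega+\eps\,i\partial\psi\wedge\bar\partial\psi.\]
Thus $\omega_\eps$ is transversely K\"ahler and $d\psi$ is bounded with respect to it. The map $\Phi_\eps$ is a moment map for $\omega_\eps$ which vanishes on $\fh$. Its zero fibre $Z_\eps$ is closed in $M'$ and equals its own regular part. The restriction of $\psi$ to $Z_\eps$ is proper and has bounded differential in the reduced metric.
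\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{theorem;kaehler}]
\eqref{item;commute}~Let $Z_\eps$ be the zero fibres of the data of Lemma~\ref{lemma;approximate}, and let $\delta_\eps$ and $R_\eps$ be their codifferentials and resolvents. Put $R=(1+\Delta)^{-1}$.

Near $Z^\circ\times\{0\}$ the set of all $(x,\eps)\in M'\times\R$ with $\Phi_\eps(x)\in\ann(\fn)$ is a manifold on which $\eps$ is a submersion. Lift $\partial/\partial\eps$ to an invariant vector field. Its flow gives $K$-equivariant open embeddings $O_\eps\to Z_\eps$, where the $O_\eps\subseteq Z^\circ$ are invariant open sets such that each compact subset of $Z^\circ$ lies in $O_\eps$ for small $\eps$. We use these to identify $O_\eps$ with a subset of $Z_\eps$. By equivariance this preserves invariant horizontal forms. As $\eps\to0$, the reduced metric, complex structure and density of $Z_\eps$ converge to those of $Z^\circ$, smoothly on compact sets.

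Let $a\in\Omega_c(Z^\circ)$, and let $a_\eps\in\Omega_c(Z^\circ)$ be supported in a fixed compact set and converge uniformly to $a$. We claim that
\begin{equation}\label{equation;limit}
R_\eps a_\eps\longrightarrow Ra\quad\text{weakly in $L^2$ on each compact subset of $Z^\circ$.}
\end{equation}
Put $u_\eps=R_\eps a_\eps$. By~\eqref{equation;resolvent} and Lemma~\ref{lemma;complete}, each of the five forms
\[u_\eps,\quad du_\eps,\quad\delta_\eps u_\eps,\quad d\delta_\eps u_\eps,\quad\delta_\eps du_\eps\]
has norm on $Z_\eps$ at most that of $a_\eps$, which tends to $\norm a$. So every sequence of $\eps$ tending to $0$ has a subsequence along which all five converge weakly on every compact subset of $Z^\circ$. The limits are invariant and horizontal. They have norm at most $\norm a$ on every compact set, so they are square-integrable on $Z^\circ$. Let $u$ be the first limit. Since the coefficients of $\delta_\eps$ converge smoothly to those of $\delta$, the other four are the distributions $du$, $\delta u$, $d\delta u$ and $\delta du$, and we have $u+d\delta u+\delta du=a$. Thus $u$ satisfies~\eqref{equation;domain}. By Theorem~\ref{theorem;stokes} it lies in the domain of $\Delta$, and therefore $u=Ra$. The limit does not depend on the subsequence, which proves~\eqref{equation;limit}.

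Now let $A$ be a K\"ahler operator of $Z^\circ$ and $A_\eps$ the corresponding operator of $Z_\eps$. Lemma~\ref{lemma;complete} gives $A_\eps R_\eps a=R_\eps A_\eps a$. We have $A_\eps\to A$ uniformly on compact sets. Applying~\eqref{equation;limit} to the families $a$ and $A_\eps a$ we obtain $ARa=RAa$. Since $\Omega_c(Z^\circ)$ is dense in $L^2$, this proves~\eqref{item;commute}.

\eqref{item;hodge}--\eqref{item;riemann}~By~\eqref{item;commute} the K\"ahler operators preserve $\cH=\ker(R-1)$, and $\cH\cong H_{(2)}(\bY)$ by Theorem~\ref{theorem;stokes}. This gives~\eqref{item;hodge}. Multiplication by $\omega^{n-k}$ is pointwise injective on $k$-forms, so it maps $\cH^k$ injectively to $\cH^{2n-k}$. These spaces have the same finite dimension, which gives~\eqref{item;lefschetz}. In~\eqref{item;riemann} let $\alpha$ be the harmonic representative of $a$. The form $\omega^{n-k+1}\wedge\alpha$ is harmonic and exact, so it vanishes and $\alpha$ is pointwise primitive. By Weil's formula for the Hodge operator on primitive forms, the expression in~\eqref{item;riemann} equals $(n-k)!\,\norm\alpha^2$.
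\end{proof}

\subsection{Local cohomology}\label{subsection;local}

The theorem has a consequence for every symplectic datum, K\"ahler or not, because the local models are K\"ahler. In the notation of Proposition~\ref{proposition;good} let $V\ne0$. The unit sphere of $V$, with the group $K_x\times\mathrm U(1)$ and the subspace $\fn_x\oplus\mathfrak u(1)$, is a compact K\"ahler datum with $\fh=\mathfrak u(1)$. Let $\bY_x$ be the regular part of its quotient, which has dimension $2m-2$, and let $\omega_x$ be its K\"ahler form.

\begin{corollary}\label{corollary;local}
The cohomology of the stalk of $\cL$ at $x$ is
\[\Lambda\fa^*\otimes\bigl(H_{(2)}(\bY_x)/\omega_xH_{(2)}(\bY_x)\bigr).\]
\end{corollary}

\begin{proof}
Let $L^\circ$ be the intersection of $Z_V^\circ$ with the unit sphere. We have $\cD(L)=\cD(L^\circ)$, as we see by applying Lemma~\ref{lemma;patch}\eqref{item;patch} to the product of a form on $L$ and a cutoff function of $r$. The standard contact form $\vartheta$ is $\fn_x$-horizontal on $L^\circ$, because $\Phi_V$ vanishes on $\fn_x$ there. So $L^\circ$ is the regular part of the zero fibre that defines $\bY_x$.

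By Remark~\ref{remark;average} we may compute $H(L^\circ)$ with $\mathrm U(1)$-invariant forms. These are the forms $a+\vartheta\wedge b$ with $a$ and $b$ in the $L^2$-complex of $\bY_x$. Since $d\vartheta$ is a nonzero multiple of $\omega_x$, we obtain a Gysin sequence
\[
H^{k-2}_{(2)}(\bY_x)\xrightarrow{\omega_x}H^k_{(2)}(\bY_x)\longrightarrow H^k(L)\longrightarrow H^{k-1}_{(2)}(\bY_x)\xrightarrow{\omega_x}H^{k+1}_{(2)}(\bY_x).
\]
By Theorem~\ref{theorem;kaehler}\eqref{item;lefschetz} the last map is injective for $k<m$ and the first is surjective for $k\ge m$. The result now follows from~\eqref{equation;stalk}.
\end{proof}

\section{Proper Hamiltonian stacks}

In this section we replace the ambient manifold by a stack. Throughout, $\bG$ is a compact connected \'etale Lie group stack with finitely generated fundamental group, and $\bX$ is a Hamiltonian $\bG$-stack in the sense of~\cite[\S\,7.3]{HS} whose coarse moduli space is compact.

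\subsection{A global presentation}

\begin{definition}
The action is \emph{proper} if the morphism $\bG\times\bX\to\bX\times\bX$ given by the projection and the action is representable, separated and proper.
\end{definition}

Neither $\bG$ nor $\bX$ is required to be separated. For instance, let $\bG=[K/H]$ and $\bX=[M/H]$, where $K$ is a compact Lie group acting on a manifold $M$. The base change of the above morphism to $M\times M$ is the map $K\times M\to M\times M$, so the action is proper. This includes all compact toric quasifolds. The next theorem says that these examples are typical.

\begin{theorem}\label{theorem;proper}
Suppose that the action is proper. Then there exist a compact connected Lie group $K_0$ with Lie algebra $\Lie(\bG)\oplus E$, where $E$ is central, a compact $K_0$-orbifold $\mathbf O$, and a $\Lie(\bG)$-equivariant equivalence $\bX\simeq[\mathbf O/E]$, where $E$ acts as a vector group.
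\end{theorem}

\begin{proof}
By~\cite[\S\,6.5]{HS} the stack $\bG$ is presented by a crossed module $\partial\colon A\to G$, where $G$ is a compact connected Lie group and $A$ is discrete. The action of $G$ on $A$ is trivial, so $A$ is abelian and $\partial(A)$ is central. The group $A$ is a quotient of $\pi_1(\bG)$, so it is finitely generated. By~\cite[Appendix~B]{HS} the stack $\bX$ is presented by a foliation groupoid $X_\bullet$ on which the crossed module acts strictly, with $X_0=G\times\Sigma$, where $\Sigma$ is a Hausdorff atlas of $\bX$ and $G$ acts by left translation.

Let $\Gamma=X_\bullet/G$, a Lie groupoid over $\Sigma$. Then $X_\bullet$ is the action groupoid $\Gamma\ltimes(G\times\Sigma)$ for an action $\gamma\cdot(g,y)=(g\phi(\gamma)^{-1},\gamma\cdot y)$, where $\phi\colon\Gamma\to G$ is a homomorphism. The action of $A$ on $X_1$ descends to $\Gamma_1$. There it is multiplication by a central family of loops $a_y$, which we label so that $\phi(a_y)=\partial(a)$. The base change of $\bG\times\bX\to\bX\times\bX$ to $\Sigma\times\Sigma$ is $[\Gamma_1/A]$. So properness means that $\Gamma_1\to\Gamma_1/A$ is a principal $A$-bundle and that $\Gamma/A$ is a proper Hausdorff Lie groupoid.

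Put $E=A\otimes\R$ and write $\bar a=a\otimes1$. A partition of unity on $\Gamma_1/A$ gives a smooth map $f\colon\Gamma_1\to E$ with $f(a\gamma)=f(\gamma)+\bar a$. The function $f(\gamma')+f(\gamma)-f(\gamma'\gamma)$ descends to a smooth $2$-cocycle on $\Gamma/A$. The differentiable cohomology of a proper Lie groupoid vanishes in positive degrees~\cite[Proposition~1]{Cr}, so this cocycle is the coboundary of some $b\colon\Gamma_1/A\to E$. Then $\psi=f-b$ is a homomorphism $\Gamma\to E$ with $\psi(a_y)=\bar a$.

Let $\mathbf O$ be the stack presented by $\Gamma\ltimes(G\times E\times\Sigma)$, where $\Gamma$ acts through $(\phi,\psi)$. It is a principal $E$-bundle over $\bX$, so it has discrete isotropy groups, and $[\mathbf O/E]\simeq\bX$ equivariantly. Let $A'$ be a free complement to the torsion subgroup of $A$. The map $a\mapsto(\partial(a),\bar a)$ embeds $A'$ as a discrete cocompact central subgroup of $G\times E$. Put $K_0=(G\times E)/A'$. Dividing by $A'$, we see that $\mathbf O$ is also presented by $(\Gamma/A')\ltimes(K_0\times\Sigma)$, on which $K_0$ acts by left translation. This groupoid is proper because $\Gamma/A'$ is a finite cover of $\Gamma/A$. So $\mathbf O$ is an orbifold. It is compact because $K_0$ and $\Sigma/\Gamma$ are compact.
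\end{proof}

\subsection{Singular reduction}

Let $\fl$ be any Lie subalgebra of $\Lie(\bG)$. The points of $\bX$ at which the moment map vanishes on $\fl$ and $\fl$ acts locally freely form an \'etale stack. By a form on the regular part $\bY$ of the reduction of $\bX$ by $\fl$ we mean an $\fl$-basic form on this stack. We call $\bX$ \emph{K\"ahler} if it has a complex structure, preserved by $\Lie(\bG)$, for which the symplectic form is a K\"ahler form.

\begin{corollary}\label{corollary;stack}
Suppose that $\bG$ acts properly on $\bX$. For every Lie subalgebra $\fl$ of $\Lie(\bG)$ there is a reduction datum with $M$ compact whose smooth invariant horizontal forms on $Z^\circ$ are the forms on $\bY$. The datum is K\"ahler if $\bX$ is. Hence Theorem~\ref{theorem;stokes} holds for $\bY$, and so does Theorem~\ref{theorem;kaehler} if $\bX$ is K\"ahler.
\end{corollary}

\begin{proof}
The orbifold $\mathbf O$ is oriented, being a principal $E$-bundle over a symplectic stack. Let $q$ be its dimension, choose a $K_0$-invariant metric, and let $M$ be the coarse moduli space of its oriented orthonormal frame bundle. This is a compact manifold with an action of $K_0\times\mathrm{SO}(q)$. The ideal $\fh=E\oplus\mathfrak{so}(q)$ acts locally freely, the local leaf spaces of its orbits are \'etale charts of $\bX$, and the tensors on $\bX$ are the $\fh$-invariant transverse tensors on $M$. In particular the symplectic form, the moment map and the complex structure pull back to $M$. Put $\fn=\fl\oplus\fh$ and let $K$ be the closure of the corresponding connected subgroup $N$. As in Example~\ref{example;subgroup} this is a reduction datum. Since $N$ is dense in $K$, a smooth form on $Z^\circ$ is $\fn$-basic if and only if it is $K$-invariant and horizontal.
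\end{proof}

For $\fl=0$ the integral of \S\,\ref{subsection;complex} gives a Liouville measure on $\bX$ itself; cf.~\cite[\S\,10]{HS}. Integration on transversely symplectic Riemannian foliations is treated by Lin and Sjamaar~\cite{LS}.

\section{Convex polytopes}\label{section;polytope}

We return to Example~\ref{example;polytope}. The unimodality obtained here is Karu's theorem~\cite{Ka}. We include the deduction to show that Theorem~\ref{theorem;kaehler} contains it.

For a proper nonempty face $F$ of a polytope $Q$ let $Q/F$ be the face figure, a polytope of dimension $\dim Q-\dim F-1$. Stanley's toric $h$-polynomial~\cite{St} of the polar of $Q$ is defined by the recursion
\begin{equation}\label{equation;stanley}
h_Q(t)=\sum_{\emptyset\ne F\subseteq Q}(t-1)^{\dim F}g_{Q/F}(t).
\end{equation}
Here $g_{Q/Q}=1$, and for a nonempty polytope $Q'$ the polynomial $g_{Q'}$ is the part of $(1-t)h_{Q'}(t)$ of degree at most $\frac12\dim Q'$.

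\begin{example}
We check that $H_{(2)}(\bY_Q)$ vanishes in odd degrees and that $\sum_p\dim H^{2p}_{(2)}(\bY_Q)\,t^p=h_Q(t)$. The set $Z^\prin$ is the product of $K$ and the relative interior $Q^{\mathrm{int}}$ of $Q$. So the invariant horizontal forms are bigraded, like Lagerberg's superforms~\cite{La}. Let us say that the elements of $\Lambda^p(\fk/\fn)^*\otimes\Omega^q(Q^{\mathrm{int}})$ have \emph{bidegree} $[p,q]$. In action-angle coordinates the Euclidean metric is diagonal, so different bidegrees are pointwise orthogonal. The differential has bidegree $[0,1]$ and $\omega$ has bidegree $[1,1]$. Hence $\cL$ is a direct sum of complexes $\cL^{[p,\bullet]}$ of sheaves on $Q$. We show by induction on $\dim Q$ that the cohomology lies in the bidegrees $[p,p]$ and has the stated dimensions.

Let $x$ lie over the interior of a proper face $F$ of dimension $f$, and let $I$ be the set of coordinates that vanish on $F$. Then $K_x$ is the coordinate torus indexed by $I$, and we have $V_0=0$, $V=\C^I$ and $\dim\fa=f$. The $L^2$-complex of $\bY_x$ is that of $\bY_{Q/F}$. The normal form can be taken to be affine in the action and in the angle coordinates, so it respects bidegrees, with $\fa^*$ in bidegree $[1,0]$. By Corollary~\ref{corollary;local}, Theorem~\ref{theorem;kaehler}\eqref{item;lefschetz} and induction, the cohomology of $\cL$ along the interior of $F$ is a constant sheaf with stalk $\bigoplus_{l,j}\Lambda^l\fa^*\otimes G_j$, where $G_j$ has bidegree $[j,j]$ and $\sum_j\dim G_j\,t^j=g_{Q/F}(t)$. The same holds for $F=Q$.

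The compactly supported cohomology of the open face therefore lies in the bidegrees $[l+j,f+j]$ with $l\le f$. Filtering $Q$ by its skeleta, we find that $H_{(2)}(\bY_Q)$ vanishes in bidegree $[p,q]$ for $p>q$. Poincar\'e duality exchanges $[p,q]$ with $[n-p,n-q]$, so it also vanishes for $p<q$. Taking the Euler characteristic of $\cL^{[p,\bullet]}$, multiplying by $(-t)^p$ and summing over $p$ gives
\[
\sum_p\dim H^{2p}_{(2)}(\bY_Q)\,t^p=\sum_F(-1)^{\dim F}(1-t)^{\dim F}g_{Q/F}(t),
\]
which is~\eqref{equation;stanley}. Theorem~\ref{theorem;kaehler}\eqref{item;lefschetz} now shows that the coefficients of $h_Q$ are nonnegative and unimodal for every convex polytope $Q$.
\end{example}

\end{document}
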